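# The Markus conjecture for convex affine manifolds and for Kleinian affine 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the holonomy group of a closed affine manifold with parallel volume preserves no nonempty proper convex subset of $\mathbb R^n$. This settles the convex case of the Markus conjecture in every dimension; it was previously known up to dimension five. We use this result to prove the Kleinian Markus conjecture in dimension three. We also show that every quasi-homogeneous convex affine domain is the product of a vector space and a real Siegel domain.

## 1. Introduction

Let $M$ be a closed connected affine $n$-manifold, with developing map $D:\widetilde M\to\mathbb R^n$ and holonomy group $\Gamma\subset\mathrm{Aff}(\mathbb R^n)$. Write $L(g)$ for the linear part of an affine map $g$. The manifold has *parallel volume* if $|\det L(g)|=1$ for all $g\in\Gamma$. It is *complete* if $D$ is a diffeomorphism onto $\mathbb R^n$. The Markus conjecture (1962) asserts that parallel volume implies completeness.

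We call $M$ *Kleinian* if $M=\Omega/\Gamma$, where $\Gamma$ acts freely and properly discontinuously on a domain (a nonempty connected open set) $\Omega\subset\mathbb R^n$. It is *convex* if, in addition, $\Omega$ is convex. A domain is *quasi-homogeneous* if its affine automorphism group $\mathrm{Aut}(\Omega)$ acts cocompactly on it.

### Previous results

The conjecture holds for nilpotent holonomy (Fried–Goldman–Hirsch [FGH]) and for linear holonomy of discompacity at most one, which includes flat Lorentzian manifolds (Carrière [Ca]). Goldman and Hirsch [GH1, GH2] proved that, under parallel volume, $\Gamma$ preserves no nonempty proper algebraic subset of $\mathbb R^n$.

Jo and Kim [JK] proved the convex case for $n\le5$, by classifying line-free quasi-homogeneous convex domains up to dimension four. In higher dimensions they excluded parallel volume under the extra hypothesis that an orbit of the identity component $\mathrm{Aut}^0(\Omega)$ accumulates on $\partial\Omega$. Dimension five is still the bound recorded in November 2026 in [DGH2, §1.1].

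The Kleinian case is known for linear holonomy in $\mathrm U(m,1)$ or $\mathrm{SO}(3,\mathbb C)$ (Tholozan [Th]). Diaf, Galiay and Hanounah proved it for linear holonomy in $\mathrm{SO}(2,2)$ [DGH1] or in a semisimple group of real rank one, and for virtually solvable holonomy [DGH2]. Work of Hanounah cited in [DGH2, §1.1] concerns linear holonomy that is not Zariski dense in $\mathrm{SL}_3(\mathbb R)$. The Kleinian case has remained open in every dimension $n\ge3$.

### New results

**Theorem A.** *Let $M$ be a closed connected affine $n$-manifold with parallel volume. The only $\Gamma$-invariant convex subsets of $\mathbb R^n$ are $\emptyset$ and $\mathbb R^n$. Consequently:*

1. *The developing image meets every affine hyperplane.*
2. *If the developing image is convex, or merely star-shaped, then it is $\mathbb R^n$.*
3. *Every closed convex affine manifold with parallel volume is complete.*

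Theorem A does not assume that $D$ is injective or that $\Gamma$ is discrete. Its first consequence is the starting point for the next result, which has no convexity hypothesis.

**Theorem B.** *If $\Gamma\subset\mathrm{SL}_3(\mathbb R)\ltimes\mathbb R^3$ acts freely, properly discontinuously and cocompactly on a domain $\Omega\subset\mathbb R^3$, then $\Omega=\mathbb R^3$.*

The new case of Theorem B is that of Zariski dense linear holonomy.

**Theorem C.** *Every quasi-homogeneous convex domain $\Omega\ne\mathbb R^n$ is affinely equivalent to*
$$\mathbb R^d\times\{(x,y)\in X\times Y:\ y-Q(x)\in C\}.$$
*Here $X$ and $Y\neq0$ are vector spaces, $C\subset Y$ is an open convex cone containing no line, and $Q:X\to\overline C$ is a homogeneous quadratic map that vanishes only at $0$.*

For line-free domains, Theorem C was known in the homogeneous case (Vinberg [Vi]) and when a discrete group acts cocompactly, in which case $X=0$ (Vey [Ve]). The automorphisms $(x,y)\mapsto(tx,t^2y)$ show that the extra hypothesis of Jo and Kim always holds, which answers the question left open in [JK, §8]. Theorem C also gives a second, independent proof of Theorem A(3).

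We do not prove the Markus conjecture in general.

### Results quoted

Apart from standard topology, Lie theory and convexity, the proofs of Theorems A and C are self-contained. Theorem B uses three further results.

* **(R1)** A closed flat Lorentzian manifold is complete [Ca].
* **(R2)** If a discrete virtually solvable subgroup of $\mathrm{SL}_n(\mathbb R)\ltimes\mathbb R^n$ acts freely, properly discontinuously and cocompactly on a domain $\Omega$, then $\Omega=\mathbb R^n$ [DGH2, first main theorem].
* **(R3)** In a Zariski dense subgroup of $\mathrm{SL}_n(\mathbb R)$, the elements with $n$ real eigenvalues of distinct moduli form a Zariski dense set [BL, Pr].

For an open or closed convex set $K$, we write $\operatorname{rec}K=\{v:K+\mathbb R_{\ge0}v\subset K\}$ for its recession cone. It is a closed convex cone, it contains the direction of every ray in $\overline K$, and it is $\{0\}$ exactly when $K$ is bounded. See [Ro, §§8, 18] for this and for the basic facts on faces.

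## 2. Proof of Theorem A

After passing to a double cover, we may assume that $\Gamma$ preserves $\omega=dy_1\wedge\dots\wedge dy_n$. Orient $M$ by $D^*\omega$. Let $\pi=\pi_1(M)$ act on $\mathbb R^n$ through the holonomy. Fix a smooth compactly supported function $\psi\ge0$ on $\widetilde M$ with
$$\sum_{\gamma\in\pi}\psi\circ\gamma=1. \tag{1}$$

**Lemma 2.1** (Goldman–Hirsch [GH1]). *The group $\Gamma$ preserves no proper affine subspace.*

*Proof.* Let $p$ lie in such a subspace. The map $f(x)=\sum_\gamma\psi(\gamma^{-1}x)\,\gamma p$ is equivariant and takes values in the subspace, so $f^*\omega=0$. The straight-line homotopy from $D$ to $f$ is equivariant. Stokes' theorem gives $\operatorname{vol}(M)=\int_MD^*\omega=\int_Mf^*\omega=0$, which is absurd. ∎

The next proposition is the key step. Its proof uses the Ruelle–Sullivan current [RS] of an invariant measure on the fibre of a flat bundle; compare Hirsch–Thurston [HT]. We take Lebesgue measure restricted to the *complement* of an invariant open set.

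**Proposition 2.2.** *If $U\subset\mathbb R^n$ is nonempty, open, contractible and $\Gamma$-invariant, then $D^{-1}(U)$ has full measure in $\widetilde M$.*

*Proof.* Consider the oriented $2n$-manifold $\mathcal E=(\widetilde M\times\mathbb R^n)/\pi$ and its open subset $\mathcal E_U=(\widetilde M\times U)/\pi$. For a form $\alpha$ on $\mathcal E$, let $\alpha_y$ be the restriction of its lift to $\widetilde M\times\{y\}$. For a compactly supported $n$-form $\alpha$, put
$$T(\alpha)=\int_{\mathbb R^n\setminus U}\Big(\int_{\widetilde M}\psi\,\alpha_y\Big)dy .$$
The integrand has compact support in $\widetilde M\times\mathbb R^n$.

*Step 1: $T(d\beta)=0$ for every compactly supported $(n-1)$-form $\beta$.* Integrate by parts on $\widetilde M$ and insert (1). In the term indexed by $\gamma$, change variables by the diagonal action of $\gamma^{-1}$. This action preserves the lift of $\beta$, the set $U$ and the measure $dy$. Therefore
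$$
\begin{aligned}
T(d\beta)&=-\sum_\gamma\int_{\mathbb R^n\setminus U}\int_{\widetilde M}(\psi\circ\gamma)\,d\psi\wedge\beta_y\;dy\\
&=-\sum_\gamma\int_{\mathbb R^n\setminus U}\int_{\widetilde M}\psi\,d(\psi\circ\gamma^{-1})\wedge\beta_y\;dy=0 .
\end{aligned}
$$
Only finitely many terms are nonzero, and the last equality follows by differentiating (1).

*Step 2: $T$ vanishes on all closed compactly supported $n$-forms.* Both $\mathcal E_U$ and $\mathcal E$ are bundles over $M$ with contractible fibres. So the inclusion induces an isomorphism on $H_n$. By Poincaré duality, extension by zero $H^n_c(\mathcal E_U)\to H^n_c(\mathcal E)$ is an isomorphism.

A closed compactly supported $n$-form can thus be written as $\alpha'+d\beta$, where $\beta$ has compact support and $\alpha'$ has compact support in $\mathcal E_U$. Since $\alpha'_y=0$ for $y\notin U$, we have $T(\alpha')=0$. Step 1 handles $d\beta$.

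*Step 3: evaluation on a Thom form.* Choose a Riemannian metric on $M$. Take $\varepsilon>0$ smaller than its injectivity radius and such that $D$ is injective on every $\varepsilon$-ball of $\widetilde M$. Let
$$N=\{(x,z)\in\widetilde M\times\widetilde M:\ d(x,z)<\varepsilon\}/\pi .$$
The map $(x,z)\mapsto(x,D(z))$ identifies $N$ with an open subset of $\mathcal E$. The projection to $z$ makes $N$ an oriented open disc bundle over $M$.

Let $\tau$ be a Thom form of this bundle. It is closed and compactly supported in $N$, and the restriction $\tau^z$ of its lift to each fibre $B(z,\varepsilon)\times\{z\}$ has integral $1$. Extend $\tau$ by zero to $\mathcal E$. Then $\tau_y=\sum_{D(z)=y}\tau^z$.

Put $A=\widetilde M\setminus D^{-1}(U)$, and let $dz$ be the measure given by $D^*\omega$. Inserting (1) and changing variables as in Step 1, we get
$$
\begin{aligned}
T(\tau)&=\sum_\gamma\int_A\psi(\gamma z)\Big(\int_{\widetilde M}\psi\,\tau^z\Big)dz\\
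&=\sum_\gamma\int_A\psi(z)\Big(\int_{\widetilde M}(\psi\circ\gamma^{-1})\,\tau^z\Big)dz
=\int_A\psi\,dz=\operatorname{vol}(A/\pi).
\end{aligned}
$$
By Step 2 this number is zero. ∎

*Proof of Theorem A.* Suppose that $K$ is a nonempty proper invariant convex set. Its closure is also proper, so assume that $K$ is closed. Lemma 2.1, applied to its affine hull, shows that $K$ has nonempty interior.

If $\operatorname{rec}K$ were a linear subspace $W$, then $K/W$ would be a compact convex body in $\mathbb R^n/W$. Its barycentre would be fixed by $\Gamma$, contradicting Lemma 2.1. So there is $v\in\operatorname{rec}K$ with $-v\notin\operatorname{rec}K$. Since $K$ is an intersection of half-spaces, there is an affine function $\ell$ with $\ell\ge0$ on $K$ and $\ell(x+tv)=\ell(x)+t$.

If $x\notin K$, then $x-tv\notin K$ for all $t\ge0$. Hence
$$(x,t)\longmapsto x-t\max\{0,\ell(x)+1\}\,v,\qquad 0\le t\le1,$$
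is a deformation retraction of $\mathbb R^n\setminus K$ onto the half-space $\{\ell\le-1\}$.

Thus $\operatorname{int}K$ and $\mathbb R^n\setminus K$ are disjoint, nonempty, contractible, invariant open sets. By Proposition 2.2 both preimages under $D$ have full measure, a contradiction.

If the connected set $D(\widetilde M)$ missed a hyperplane, its convex hull would be a proper invariant convex set. This proves (1). The points about which a set is star-shaped form a convex subset of it, and for $D(\widetilde M)$ this subset is invariant. This proves (2), and (3) follows. ∎

## 3. Proof of Theorem B

Let $\Omega$ and $\Gamma$ be as in Theorem B, and put $M=\Omega/\Gamma$. We may replace $\Gamma$ by a subgroup of finite index, so assume that the Zariski closure $G$ of $L(\Gamma)$ is Zariski connected.

If $G$ is solvable, (R2) applies. If $G$ is irreducible on $\mathbb R^3$, its Lie algebra is conjugate to $\mathfrak{so}(3)$, $\mathfrak{so}(2,1)$ or $\mathfrak{sl}_3(\mathbb R)$. In the first two cases $M$ is complete, by Hopf–Rinow and by (R1) respectively. It remains to rule out two cases: $G$ is reducible and nonsolvable, or $G=\mathrm{SL}_3(\mathbb R)$.

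### 3.1. A consequence of properness

For $E\in\mathrm{SL}_3(\mathbb R)$ with $E_{13}\ne0$, define
$$\theta(E)=E_{22}-\frac{E_{12}E_{23}}{E_{13}}=-\frac{(E^{-1})_{13}}{E_{13}} .$$
Given affine coordinates on $\mathbb R^3$, put
$$I=\{t\in\mathbb R:\ (s,t,0)\in\Omega\text{ for some }s\}.$$
This set is open, and it is **nonempty by Theorem A(1)**.

**Lemma 3.1.** *Let $\delta=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$ with $\lambda_1>1\ge\lambda_2>\lambda_3>0$. Let $\eta(x)=Ex+b$ with $E_{13}\ne0$, and suppose that $\delta^k\eta\delta^{-k}\in\Gamma$ for all $k\ge0$. Put $c=\lim\lambda_2^k\in\{0,1\}$ and*
$$R(t)=\theta(E)\,t+c\,(b_2-E_{23}b_1/E_{13}).$$
*Then $R(I)\cap I=\emptyset$.*

*Proof.* Suppose that $x=(x_1,x_2,0)$ and $y=(y_1,R(x_2),0)$ both lie in $\Omega$. Let $z_k=(\lambda_1^{-k}x_1,\lambda_2^{-k}x_2,u_k)$, where $u_k$ is determined by $(\eta z_k)_1=\lambda_1^{-k}y_1$. Then
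$$\lambda_2^ku_k\longrightarrow-(E_{12}x_2+cb_1)/E_{13}.$$
So $\lambda_2^kz_k$ and $\lambda_2^k\,\eta z_k$ are bounded, and $\lambda_2^k(\eta z_k)_2\to R(x_2)$. Since $\lambda_3<\lambda_2$, it follows that $\delta^kz_k\to x$ and $\delta^k\eta z_k\to y$.

The element $\delta^k\eta\delta^{-k}$ sends $\delta^kz_k$ to $\delta^k\eta z_k$. These elements are pairwise distinct, as their $(1,3)$ entries show. This contradicts proper discontinuity. ∎

### 3.2. The reducible nonsolvable case

Let $W$ be a $G$-invariant subspace of dimension 1 or 2. Let $V$ be whichever of $W$ and $\mathbb R^3/W$ has dimension 2. The image of $G$ in $\mathrm{GL}(V)$ is nonsolvable, so it contains $\mathrm{SL}(V)$. The second derived subgroup $\Delta$ of $\Gamma$ therefore has Zariski dense image in $\mathrm{SL}(V)$.

By (R3), some $\gamma\in\Delta$ has eigenvalues $\lambda>1$ and $\lambda^{-1}$ on $V$. In each of the coordinate systems below, $e_1$ and $e_3$ give a basis of $V$. By Zariski density we can then choose $\eta\in\Delta$ whose linear part $E$ has $E_{13}\ne0$.

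*Suppose that $\dim W=2$.* The group $\Delta$ acts trivially on the affine line $\mathbb R^3/W$. So $\gamma$ preserves each plane parallel to $W$ and has a fixed point in it. In suitable coordinates, $\gamma=\operatorname{diag}(\lambda,1,\lambda^{-1})$ and $\Delta$ preserves the function $x_2$. Lemma 3.1 applies with $\delta=\gamma$ and $R=\mathrm{id}$, contradicting $I\neq\emptyset$.

*Suppose that $\dim W=1$.* Let $\chi$ be the character by which $\Gamma$ acts on $W$. It is trivial on $\Delta$.

Assume first that $0<\chi(g)<1$ for some $g\in\Gamma$. The function $h\mapsto\operatorname{tr}_V(gh)$ is unbounded on $\Delta$, because the image of $\Delta$ is an unbounded group that spans $\operatorname{End}(V)$. The determinant of $gh$ on $V$ does not depend on $h$. So, for suitable $h\in\Delta$, the element $\delta=(gh)^2$ has eigenvalues
$$\lambda_1>1>\lambda_2=\chi(g)^2>\lambda_3>0 .$$
It has a fixed point, so it is diagonal in suitable affine coordinates, with $W=\mathbb Re_2$. Since $Ee_2=e_2$, we have $\theta(E)=1$. Again $R=\mathrm{id}$, a contradiction.

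Otherwise $|\chi|\equiv1$. A constant vector field along $W$ then descends to $M$ or to a double cover, so it is complete on $\Omega$. Hence $\Omega+W=\Omega$. Choose coordinates with $W=\mathbb Re_2$ and $\gamma(x)=\delta x+\alpha e_2$, where $\delta=\operatorname{diag}(\lambda,1,\lambda^{-1})$. Both $\delta$ and $\eta$ commute with translations along $W$, so $\delta^k\eta\delta^{-k}=\gamma^k\eta\gamma^{-k}\in\Gamma$. But now $I=\mathbb R$, which contradicts Lemma 3.1.

### 3.3. The Zariski dense case

Assume that $G=\mathrm{SL}_3(\mathbb R)$. We derive a sign condition on $L(\Gamma)$, use it to build a proper map $\Omega\to\mathbb R^3$, and compute the degree of that map in two incompatible ways.

Step 1 is modelled on Benoist's non-arithmeticity argument [Be1]. Passing from a sign condition to an invariant cone, as in Step 2, is an idea from [Be2, DGK].

**Step 1: the sign condition.** We claim that
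$$E_{13}\,(E^{-1})_{13}\ge0\qquad\text{for all }E\in L(\Gamma). \tag{2}$$

By (R3), some element of $L(\Gamma)$ has real eigenvalues of distinct moduli, none equal to $\pm1$. Take its square, invert if necessary, and put the origin at the fixed point of a corresponding element of $\Gamma$. In suitable coordinates we obtain
$$\delta=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)\in\Gamma,\qquad\lambda_1>1>\lambda_2>\lambda_3>0 .$$
Inequality (2) refers to these coordinates.

Let $\Theta$ be the closure in $\mathbb R^*$ of the set of numbers $\theta(E)$ with $E\in L(\Gamma)$ and $E_{13}(E^{-1})_{13}\ne0$. Since $I$ is open and nonempty, Lemma 3.1 gives $1\notin\Theta$. Since $\theta(E^{-1})=\theta(E)^{-1}$, the set $\Theta$ is invariant under inversion. Hence
$$H=\{t\in\mathbb R^*:\ t\Theta\subset\Theta\}$$
is a closed subgroup of $\mathbb R^*$. It contains $\lambda_2$, because $\theta(\delta E)=\lambda_2\theta(E)$.

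For $F\in L(\Gamma)$ with $F_{11}(F^{-1})_{33}\ne0$, put $\kappa(F)=(F^{-1})_{33}/F_{11}$. As $k\to\infty$,
$$(F\delta^kE)_{13}\sim\lambda_1^kF_{11}E_{13},\qquad (E^{-1}\delta^{-k}F^{-1})_{13}\sim\lambda_3^{-k}(E^{-1})_{13}(F^{-1})_{33}.$$
Thus $\lambda_2^{-k}\theta(F\delta^kE)\to\kappa(F)\theta(E)$, and so $\kappa(F)\in H$.

Choose $F\in L(\Gamma)$ such that all entries of $F$ and $F^{-1}$ are nonzero. For large $k$, the group $H$ contains
$$t_k=\lambda_2^{-k}\kappa(F\delta^kF)=\frac{\sum_j(F^{-1})_{3j}(F^{-1})_{j3}\,\lambda_j^{-k}}{\sum_jF_{1j}F_{j1}\,(\lambda_2\lambda_j)^k},$$
and $t_k\to\kappa(F)^2\ne0$.

The sequence $(t_k)$ is not eventually constant. Indeed, exponential sequences with distinct bases are linearly independent. The base $\lambda_2^2$ occurs in the denominator with a nonzero coefficient, and it differs from all the other bases, which are $\lambda_1\lambda_2=\lambda_3^{-1}$, $\lambda_2\lambda_3=\lambda_1^{-1}$ and $\lambda_2^{-1}$.

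So $H$ is not discrete, and therefore contains $\mathbb R_{>0}$. Since $1\notin\Theta$, the set $\Theta$ contains no positive number. This proves (2).

**Step 2: a proper map with uniformly bounded fibres.** We first show that $L$ is injective on $\Gamma$ and has discrete image.

The Lie algebra of the Euclidean closure of $L(\Gamma)$ is an ideal of $\mathfrak{sl}_3(\mathbb R)$, so $L(\Gamma)$ is discrete or dense. It is not dense, because (2) fails for the elementary matrix with $(1,3)$ entry $1$.

If $\Gamma$ contained a nontrivial translation, its translations would span $\mathbb R^3$, by irreducibility. Then $\Omega/(\Gamma\cap\ker L)$ would have finite volume while covering $M$ with infinite degree, which is impossible.

Give $\mathfrak{sl}_3(\mathbb R)$ the Euclidean norm $|Z|^2=\operatorname{tr}(ZZ^{\mathsf T})$. For $g\in\Gamma$, write $g\cdot Z=L(g)ZL(g)^{-1}$, and let
$$\nu(g)=\|L(g)\|\,\|L(g)^{-1}\|$$
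be the operator norm of this action. By the preceding paragraphs, $\nu$ has finite sublevel sets on $\Gamma$.

Let $N=e_3e_1^{\mathsf T}$. Then $\operatorname{tr}(N\,ENE^{-1})=E_{13}(E^{-1})_{13}$. By (2), the convex cone $\mathcal C$ generated by $\Gamma\cdot N$ satisfies $\operatorname{tr}(ZZ')\ge0$ for all $Z,Z'\in\mathcal C$. It has nonempty interior, because the adjoint representation is irreducible.

Suppose that the closed $\varepsilon$-balls about $Z$ and $Z'$ lie in $\mathcal C$. For $|u|,|u'|\le\varepsilon$, add the inequalities
$$\operatorname{tr}\big((Z+u)\,g\cdot(Z'-u')\big)\ge0,\qquad\operatorname{tr}\big((Z-u)\,g\cdot(Z'+u')\big)\ge0 .$$
This gives $\operatorname{tr}(Z\,(g\cdot Z'))\ge\operatorname{tr}(u\,(g\cdot u'))$. Maximizing over $u$ and $u'$ yields
$$\operatorname{tr}\big(Z\,(g\cdot Z')\big)\ge\varepsilon^2\nu(g). \tag{3}$$
In particular, $\operatorname{tr}(Z^2)>0$ on $\operatorname{int}\mathcal C$.

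Averaging an orbit with a partition of unity, as in Lemma 2.1, gives a smooth equivariant map $Z:\Omega\to\operatorname{int}\mathcal C$. Rescale it so that $\operatorname{tr}(Z(x)^2)=1$ for all $x$. Fix a compact set $K\subset\Omega$ with nonempty interior and $\Gamma K=\Omega$. Then (3) holds on $Z(K)$ with a uniform $\varepsilon$. Consequently there is $c_0>0$ with
$$|Z(gx)|\ge c_0\,\nu(g)\qquad(x\in K,\ g\in\Gamma). \tag{4}$$

Write $Z(x)=S(x)+a(x)$, with $S(x)$ symmetric and $a(x)$ skew-symmetric. Then $|S|^2-|a|^2=1$, so $|Z|^2=1+2|a|^2$. By (4), the map
$$a:\Omega\longrightarrow\mathfrak{so}(3)\cong\mathbb R^3$$
is proper, so it has a degree.

If $a(x)=a(x')$, then
$$\operatorname{tr}(Z(x)Z(x'))\le|S(x)|\,|S(x')|-|a(x)|^2=1 .$$
If moreover $x\in gK$ and $x'\in g'K$, then (3) gives $\nu(g^{-1}g')\le\varepsilon^{-2}$. Hence there is a compact set $K_1\subset\Omega$ such that
$$x\in gK\ \Longrightarrow\ a^{-1}(a(x))\subset g(\operatorname{int}K_1). \tag{5}$$

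**Step 3: the degree of $a$ is zero.** Let
$$\mathcal N=\{vw^{\mathsf T}:\ |v|=|w|=1,\ v\perp w\}$$
be the set of traceless matrices of rank one and norm one. We claim that $Z(x)/|Z(x)|$ approaches $\mathcal N$ as $x$ leaves every compact subset of $\Omega$.

Consider points $g_kx_k$, with $x_k\in K$ and the $g_k$ distinct, and put $E_k=L(g_k)$. After passing to a subsequence,
$$x_k\to x,\qquad E_k/\|E_k\|\to P,\qquad E_k^{-1}/\|E_k^{-1}\|\to P'.$$
Since $\nu(g_k)\to\infty$, we have $P'P=0$. So one of the nonzero $3\times3$ matrices $P,P'$ has rank one. Now $Z(g_kx_k)/\nu(g_k)\to PZ(x)P'$. This limit is traceless, has rank at most one, and is nonzero by (4). The claim follows.

The compact manifold $\mathcal N$ is doubly covered by $\mathrm{SO}(3)$, so $H_2(\mathcal N;\mathbb R)=0$. It contains no symmetric matrix. Choose a tubular neighbourhood $\mathcal T$ of $\mathcal N$ that also contains no symmetric matrix.

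For a large regular value $r$ of $|a|$, the degree of $a$ equals the degree of $a/|a|:\{|a|=r\}\to S^2$. By the claim, this map factors through $\mathcal T$, by way of $Z/|Z|$. Since $H_2(\mathcal T;\mathbb R)=0$, we get $\deg a=0$.

**Step 4: the degree of $a$ is $\pm1$.** We construct an approximate left inverse of $a$, as one does for maps with bounded fibres in Gromov's theory of macroscopic dimension.

The set $A=a(\Omega)$ is closed in $\mathfrak{so}(3)$. For each $w\in A$, choose $x_w\in a^{-1}(w)$ and $g_w\in\Gamma$ with $x_w\in g_wK$. By (5) and properness, $w$ has an open neighbourhood $V_w$ in $A$ with $a^{-1}(V_w)\subset g_wK_1$. Take a locally finite partition of unity $(\rho_w)$ subordinate to $(V_w)$, and define
$$s=\sum_w\rho_w\,x_w:\ A\longrightarrow\mathbb R^3 .$$

If $x\in gK$ and $\rho_w(a(x))\ne0$, then $g^{-1}g_wK_1$ meets $K$. So $g^{-1}g_w$ lies in a fixed finite set, and $g^{-1}x_w$ lies in a fixed compact set. Hence there is a closed Euclidean ball $B\subset\mathbb R^3$ such that
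$$x\in gK\ \Longrightarrow\ x\in gB\ \text{ and }\ s(a(x))\in gB. \tag{6}$$

The cover $\{gK\}$ of $\Omega$ has finite multiplicity $m$. Because $\Gamma$ preserves volume,
$$\int_K\#\{g:\ y\in gB\}\,dy=\sum_g\operatorname{vol}(g^{-1}K\cap B)\le m\operatorname{vol}(B)<\infty .$$
So some $y\in K$ lies in only finitely many of the convex sets $gB$. By (6), the homotopy
$$h_t(x)=(1-t)x+t\,s(a(x)),\qquad 0\le t\le 1,$$
avoids $y$ for all $x$ outside a compact subset of $\Omega$. In particular, $s^{-1}(y)$ is compact.

Use integral Alexander–Spanier cohomology, and let $u$ generate $H^3(\mathbb R^3,\mathbb R^3\setminus\{y\})$. Then $s^*u$ defines a class in $H^3_c(A)$. Its pullback by $a$ is $h_1^*u=h_0^*u$, which generates $H^3_c(\Omega)$ because $h_0$ is the inclusion and $y\in\Omega$.

The restriction $H^3_c(\mathfrak{so}(3))\to H^3_c(A)$ is onto, since the next term of the exact sequence is $H^4_c(\mathfrak{so}(3)\setminus A)=0$. Therefore $a^*:H^3_c(\mathfrak{so}(3))\to H^3_c(\Omega)$ is onto, which means that $\deg a=\pm1$.

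Steps 3 and 4 contradict each other. This proves Theorem B. ∎

## 4. Proof of Theorem C

Write $\Omega=\mathbb R^d\times\Omega'$, where $\Omega'$ contains no line. Automorphisms of $\Omega$ descend to $\Omega'$, so $\Omega'$ is quasi-homogeneous. We may therefore assume that $\Omega\subset\mathbb R^n$ contains no line. Let $G=\mathrm{Aut}(\Omega)$, and fix a compact set $K\subset\Omega$ with $GK=\Omega$.

The rescaling method below is Benzécri's [Bz]. The absence of bounded faces, the foliation by cones and the transitivity on their vertices are due to Vey and Jo [Ve, Jo1, Jo2]. We include short proofs of these facts.

For $p\in\Omega$, put $B_p=\{u:\ p\pm u\in\Omega\}$, so that $L(g)B_p=B_{gp}$. The sets $B_p$ are uniformly bounded when $p$ stays bounded, since otherwise $\overline\Omega$ would contain a line. They contain a fixed ball about $0$ when $p$ stays in a compact subset of $\Omega$. It follows that the Lie group $G$ acts properly on $\Omega$, so its orbits are closed in $\Omega$.

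**Step 1: extreme points and faces.** We prove three facts.

*(a) For each extreme point $\xi$ of $\overline\Omega$, some sequence in $G$ converges to the constant map $\xi$.*

Take $g_kb_k\to\xi$ with $g_k\in G$ and $b_k\in K$. Since $\xi$ is extreme, the diameter of $B_{g_kb_k}$ tends to $0$. Hence $L(g_k)\to0$.

*(b) Every affine function that is bounded on $\Omega$ is constant.*

These functions form a finite-dimensional space, on which the oscillation over $\Omega$ is a $G$-invariant seminorm. The line-free set $\overline\Omega$ has an extreme point. With $g_k$ as in (a), $f\circ g_k$ converges to a constant, so $f$ has oscillation $0$.

*(c) Every bounded face $\Phi$ of $\overline\Omega$ is a point.*

Otherwise, take $p$ in the relative interior of $\Phi$ and $u\ne0$ with $p\pm u\in\Phi$. Fix $q\in\Omega$ and write $p_k=(1-\frac1k)p+\frac1kq=g_kb_k$, with $b_k\in K$. The maps $L(g_k)$ are bounded, so we may assume that $b_k\to b$ and that $g_k$ converges to an affine map $g$.

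The convex set $g(\Omega)\subset\overline\Omega$ has $p=g(b)$ in its relative interior, so it lies in $\Phi$. By (b), $g$ is constant, and thus $L(g_k)\to0$. This contradicts $(1-\frac1k)u\in B_{p_k}=L(g_k)B_{b_k}$.

**Step 2: the slices are cones.** Let $Y$ be the span of $\operatorname{rec}\Omega$, and let $C$ be the interior of $\operatorname{rec}\Omega$ in $Y$. By (b), $Y\ne0$. Both $Y$ and $C$ are invariant under $L(G)$. For $q\in\Omega$, call $\Omega_q=\Omega\cap(q+Y)$ the *slice* through $q$. Its closure is $\overline\Omega\cap(q+Y)$.

Fix $p\in\Omega$ and $v\in C$. Choose $f_k\in G$ with $a_k=f_k(p+kv)\in K$. From now on we pass to subsequences without comment. In particular, $a_k\to a\in K$. Put
$$h_k=k\,L(f_k)|_Y,\qquad C_k=\tfrac1k(\Omega_p-p).$$
Then $C\subset C_k\subset C_1$ and $h_k(C_k-v)=\Omega_{a_k}-a_k$. So $h_k$ maps $(C_k-v)\cap(v-C_k)$ onto $B_{a_k}\cap Y$. Both of these sets lie between two fixed balls about $0$ in $Y$. Hence $h_k\to h\in\mathrm{GL}(Y)$, and $hC=C$.

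Put $z=a-hv=\lim f_k(p)\in\overline\Omega$. If $q\in\Omega_a$, then $h_k^{-1}(q-a)+v\in C_k$ for large $k$. In the limit, $h^{-1}(q-z)\in\overline C$. Thus $\overline{\Omega_a}\subset z+\overline C$. The reverse inclusion holds because $z\in\overline\Omega$. Therefore $\Omega_a=z+C$.

Now let $\Omega_q$ be any slice, and let $\xi$ be an extreme point of its closure. Consider the face of $\overline\Omega$ that has $\xi$ in its relative interior. A recession direction of this face would lie in $Y$ and would give a segment centred at $\xi$ in $\overline{\Omega_q}$. So the face is bounded, and by (c), $\xi$ is extreme in $\overline\Omega$.

By (a), there are $g_k\in G$ with $g_kz\to\xi$. For $q'\in\Omega_q$ and large $k$,
$$q'+g_kz-\xi\in\Omega\cap(g_kz+Y)=g_kz+C .$$
Thus $q'-\xi\in C$. As before, it follows that $\Omega_q=\xi+C$.

**Step 3: $\Omega+Y=\mathbb R^n$.** The open convex set $U=\Omega+Y$ is $G$-invariant, and it is the increasing union of the sets $\Omega-kv$. Suppose that $U\ne\mathbb R^n$. If $\operatorname{rec}U$ were a linear subspace, the quotient of $U$ by it would be bounded, contradicting (b). So there is $u\in\operatorname{rec}U$ with $p-u\notin U$.

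Put $u_k=L(f_k)u$. A fixed small multiple of $u$ lies in $B_p\subset B_{p+kv}$, so $(u_k)$ is bounded, and we may assume that $u_k\to u_\infty$. For each $t\ge0$, we have $a_k+tu_k\in\Omega$ for large $k$. Hence $u_\infty\in\operatorname{rec}\Omega\subset Y$. But $a_k-u_k\notin U$ gives $a-u_\infty\notin U$, a contradiction.

It follows that the sets $B_{p+kv}$ increase to $\mathbb R^n$. Their images under $L(f_k)$ are uniformly bounded, so $L(f_k)\to0$. Thus $f_k$ converges to the constant map $z$.

**Step 4: the vertices form a smooth graph.** Write $\mathbb R^n=X\oplus Y$. By Steps 2 and 3,
$$\Omega=\{(x,y):\ y-F(x)\in C\}$$
for some map $F:X\to Y$. For every linear form $\ell$ on $Y$ that is nonnegative on $C$, the function $\ell\circ F$ is convex. These forms span $Y^*$, so $F$ is continuous.

The vertex map $\sigma(x,y)=(x,F(x))$ is $G$-equivariant. Hence $\phi_k(q)=\sigma(q)+k(q-\sigma(q))$ is a bijection of $\Omega$ that commutes with $G$, and so $G\phi_k(K)=\Omega$.

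Given $q\in\Omega$, choose $b_k\in K$ with $\phi_k(b_k)\in Gq$, and assume that $b_k\to b$. Then
$$f_k\phi_k(b_k)=f_k(\sigma(b_k))+h_k(b_k-\sigma(b_k))\longrightarrow z+h(b-\sigma(b))\in\Omega_a .$$
The orbit $Gq$ is closed in $\Omega$, so it meets $\Omega_a$. Thus $\sigma(q)\in Gz$, and the graph of $F$ is the orbit $Gz$.

The projection $G/G_z\to\mathbb R^n/Y\cong X$ is a smooth equivariant bijection, hence a diffeomorphism. Therefore $F$ is smooth.

**Step 5: rescaling to a quadratic map.** Choose $\ell\in Y^*$ positive on $\overline C\setminus\{0\}$. The sublevel sets of $(x,y)\mapsto\ell(y)$ in $\overline\Omega$ have trivial recession cone, so they are compact. Hence $\ell(F(x))\to\infty$ as $|x|\to\infty$.

For small $\varepsilon>0$, the function $\ell(F(x))-\varepsilon|x|^2$ therefore has a local minimum. At that point the Hessian of $\ell\circ F$ is positive definite. After a translation and a shear, we may assume that this point is $0$ and that
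$$F(x)=Q(x)+o(|x|^2),$$
with $Q$ homogeneous quadratic. By convexity $Q$ takes values in $\overline C$, and $Q(x)\ne0$ for $x\ne0$.

Put $\Omega_Q=\{(x,y):\ y-Q(x)\in C\}$. This set is convex, and its closure contains no line. Indeed, the direction $(u,w)$ of such a line would satisfy $-Q(u)\in\overline C$, which forces $u=0$, and then $\pm w\in\overline C$, which forces $w=0$.

Let $\delta_k(x,y)=(kx,k^2y)$. Then
$$\delta_k\Omega=\{(x,y):\ y-k^2F(x/k)\in C\},$$
and $k^2F(x/k)\to Q(x)$ locally uniformly. Put $q=(0,v)$ and write $\delta_k^{-1}q=g_kb_k$, with $g_k\in G$ and $b_k\in K$. The affine map $T_k=\delta_kg_k$ sends $b_k$ to $q$, and its linear part sends $B_{b_k}$ onto $\{u:\ q\pm u\in\delta_k\Omega\}$.

These last sets contain a fixed ball about $0$. They are uniformly bounded, since otherwise $\overline{\Omega_Q}$ would contain a line. So a subsequence of $(T_k)$ converges to an invertible affine map $T$. In the limit, $T\Omega\subset\overline{\Omega_Q}$ and $T^{-1}\Omega_Q\subset\overline\Omega$. Both domains are open and convex, so $T\Omega=\Omega_Q$. This proves Theorem C. ∎

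**Second proof of Theorem A(3).** Let $M=\Omega/\Gamma$ be closed and convex, with $\Omega\ne\mathbb R^n$. In the coordinates of Theorem C, the graph of $Q$ is the set of vertices of the slices of $\Omega'$. So $\Gamma$ preserves the nonempty proper algebraic set $\mathbb R^d\times\{y=Q(x)\}$. By the theorem of Goldman and Hirsch [GH2] quoted in §1, $M$ does not have parallel volume. ∎
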